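# Limit sets of positive measure in complex and quaternionic hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be $\mathrm{SU}(n,1)$ or $\mathrm{Sp}(n,1)$ with $n$ large. We construct a finitely generated Zariski dense discrete subgroup of $G$ whose limit set is nowhere dense and has positive Lebesgue measure. Thus the Ahlfors measure conjecture fails in complex and quaternionic hyperbolic spaces. The group is obtained by encoding an infinite chain of real hyperbolic subspaces in finitely many generators, by means of Higman's embedding theorem. As an application, Corlette's gap for the dimension of limit sets in $\mathrm{Sp}(n,1)$ does not extend from convex cocompact groups to finitely generated ones.

## 1. Introduction

Let $G$ be a connected simple real algebraic group of rank one, and let $X$ be its symmetric space. For a discrete subgroup $\Gamma<G$, we denote by $\Lambda\subset\partial X$ its limit set and by $\delta$ its critical exponent. We write $\operatorname{Leb}$ for the Lebesgue measure on $\partial X$. This paper concerns the following alternative for finitely generated $\Gamma$:
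$$\Lambda=\partial X\qquad\text{or}\qquad \operatorname{Leb}(\Lambda)=0. \tag{1.1}$$

**The Ahlfors measure conjecture.** For $G=\mathrm{PSL}_2(\mathbb C)$, Ahlfors conjectured (1.1) and proved it for geometrically finite groups [Ah]. Canary [Ca] reduced the general case to tameness, which was established by Agol [Ag] and Calegari–Gabai [CG]. Finite generation cannot be dropped, by an example of Abikoff [Ab].

The alternative holds for geometrically finite groups in every rank one $G$. Beyond these, several finiteness theorems of the three-dimensional theory are known to fail ([KP], [K4]; see the surveys [K2], [K3]). However, the standard geometrically infinite examples are normal subgroups of geometrically finite groups, and so they satisfy (1.1). We know of no counterexample to (1.1) in the literature.

**Theorem 1.1.** *There exists $n_0$ such that, for every $n\ge n_0$, each of the groups $\mathrm{SU}(n,1)$ and $\mathrm{Sp}(n,1)$ contains a finitely generated, torsion-free, Zariski dense discrete subgroup $\Gamma$ such that*
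$$\Lambda\text{ is nowhere dense in }\partial X\qquad\text{and}\qquad \operatorname{Leb}(\Lambda)>0 .$$

The proof applies without change to $\mathrm{SO}^\circ(n,1)$, and we include that case throughout. The real case does not imply the other two, since a real subsphere is null in $\partial X$. The number $n_0$ that we obtain is very large.

**Dimension and critical exponent.** We normalize the maximal sectional curvature of $X$ to be $-1$, and compute Hausdorff dimensions in the visual metric. For $G=\mathrm{Sp}(n,1)$, the boundary then has dimension $4n+2$. Corlette [Co] showed that a convex cocompact subgroup which is not a lattice has $\dim_H\Lambda=\delta\le 4n$. In $\mathrm{PSL}_2(\mathbb C)$, the equality $\dim_H\Lambda=\delta$ holds for all non-elementary finitely generated groups, by Bishop–Jones [BJ] and tameness. Neither statement holds for finitely generated subgroups of $\mathrm{Sp}(n,1)$.

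**Corollary 1.2.** *Let $\Gamma<\mathrm{Sp}(n,1)$ be as in Theorem 1.1. Then*
$$\delta\le 4n\qquad\text{and}\qquad \dim_H\Lambda=4n+2 .$$
*The restriction of $\operatorname{Leb}$ to $\Lambda$ is a non-zero, atomless $\Gamma$-conformal measure of dimension greater than $\delta$. It gives no mass to the conical limit set.*

**On the proof.** We build an infinite chain $Y_0,Y_1,\dots$ of real hyperbolic $k$-planes in $X$, in which consecutive planes meet along a geodesic. The boundaries $\partial Y_j$ shrink along an arc that accumulates on a set of positive measure. This is a version of Abikoff's picture. The new point is that the chain can be steered with only finitely many relative positions of consecutive planes, used in a recursive order.

We encode this order in a finitely generated subgroup of $\mathrm{SO}^\circ(k,1)$, using Higman's embedding theorem [Hi], Mihailova's fibre product [Mi], and a form of the Rips construction [Ri]. Finitely many further elements then generate a group whose limit set meets every $\partial Y_j$. Transversality of the planes keeps this limit set away from an open set.

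Rips constructions in negatively curved polygonal complexes go back to Wise [Wi]. Kapovich [K1] combined his representations of polygons of finite groups with Haglund's commensurability theorem [Ha] to make lattices of right-angled buildings virtually Kleinian. Realizations by reflection groups appear in Desgroseilliers–Haglund [DH], and have recently been used to produce pathological Kleinian groups [CT]. Section 3 follows these ideas. We give an explicit version because we need control of the rotational parts of certain elements.

Our method leaves the following question open.

**Question 1.3.** What is the least $n$ for which Theorem 1.1 holds? Can $\Gamma$ be finitely presented?

**Organization.** Section 2 collects notation and quoted results. In Section 3 we construct a discrete subgroup of $\mathrm{SO}^\circ(k,1)$ which maps to a product of surface groups with finitely generated kernel. In Section 4 we encode recursive sequences in its subgroups. Section 5 constructs the chain. Theorem 1.1 and Corollary 1.2 are proved in Section 6.

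## 2. Preliminaries

Let $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H\}$, and let $G$ be $\mathrm{SO}^\circ(n,1)$, $\mathrm{SU}(n,1)$ or $\mathrm{Sp}(n,1)$ accordingly. We regard $X$ and $\partial X$ as the sets of negative and null lines in $\mathbb K^{n,1}$. For $k<n$, the inclusion $\mathbb R^{k,1}\subset\mathbb K^{n,1}$ gives $\mathbb H^k_{\mathbb R}\subset X$ and $\mathrm{SO}^\circ(k,1)<G$.

A hyperbolic element of $\mathrm{SO}^\circ(k,1)$ is a *pure translation* if it acts trivially on the orthogonal complement of the plane spanned by its axis. The product of the reflections in two hyperplanes at positive distance is an example.

**Gromov products.** The Gromov product $(x|y)_z$ extends continuously to $x,y\in X\cup\partial X$. It is infinite only when $x=y\in\partial X$. We fix $\delta_0$ such that
$$(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta_0 . \tag{2.1}$$
We use two standard consequences of hyperbolicity.

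- **(F1)** Let $Y',Y''$ be complete totally geodesic subspaces of positive dimension, and let $x\in Y'$. If $(\xi|\eta)_x\le C$ on $\partial Y'\times\partial Y''$, then $(y|y')_x\le C+3\delta_0$ on $Y'\times Y''$.
- **(F2)** There is $c_0>0$ such that, if two geodesics are at distance at least $c_0$, the nearest point projection of one to the other has diameter at most $c_0$.

The next lemma is a familiar local-to-global statement.

**Lemma 2.1.** *Let $C\ge0$ and $T>3C+3\delta_0$. Let $[x_i,y_i]$, $1\le i\le p$, be segments of length at least $T$ such that*
$$(x_i|y_{i+1})_{y_i}\le C\quad\text{and}\quad (y_i|y_{i+1})_{x_{i+1}}\le C\qquad (i<p). \tag{2.2}$$
*Then $(x_1|y_p)_{y_1}\le C+\delta_0$.*

*Proof.* Put $w=y_p$. We show that $(x_i|w)_{y_i}\le C+\delta_0$ by descending induction. The case $i=p$ is trivial.

By (2.2), $(x_{i+1}|y_i)_{y_{i+1}}\ge T-C$, and hence $d(y_i,y_{i+1})\ge T-C$. The induction hypothesis and (2.1) give $(y_i|w)_{y_{i+1}}\le C+2\delta_0$. Therefore
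$$(y_{i+1}|w)_{y_i}\ge T-2C-2\delta_0>C+\delta_0 .$$
Since $(x_i|y_{i+1})_{y_i}\le C$, a second use of (2.1) completes the step. ∎

**Results from group theory.** Let $I_{8,q}$ denote Bourdon's building. It is the unique simply connected complex of embedded octagons in which every vertex link is the complete bipartite graph $K_{q,q}$ [Bo, Prop. 2.2.1].

**Theorem 2.2.**

1. (Haglund [Ha, Thm. 1.1]) *For $q\ge2$, any two uniform lattices in $\operatorname{Aut}(I_{8,q})$ are commensurable up to conjugacy.*
2. (Higman [Hi]; see [LS, Ch. IV]) *Every finitely generated, recursively presented group embeds in a finitely presented group with two generators.*
3. (Mihailova [Mi]) *Let $\varphi_i:\Sigma_i\to E$, $i=1,2$, be surjections from finitely generated groups onto a finitely presented group. Then $\{(u,v):\varphi_1(u)=\varphi_2(v)\}$ is finitely generated.*
4. (Scott [Sc]; see [LR]) *Every finitely generated subgroup of a closed orientable surface group is a retract of a subgroup of finite index.*

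We also use Tarski's theorem that first-order statements about real algebraic numbers are decidable.

## 3. A Rips construction with pure translations

The purpose of this section is to prove the following proposition. Its data will remain fixed for the rest of the paper.

**Proposition 3.1.** *There exist $k\ge3$, a torsion-free finitely generated discrete subgroup $W_0<\mathrm{SO}^\circ(k,1)$, a closed orientable surface group $\Sigma$ of genus at least two, a homomorphism*
$$\pi=(\pi_1,\pi_2):W_0\to\Sigma\times\Sigma,$$
*pure translations $a_1,a_2\in W_0$, and an involution $h\in \mathrm{SO}^\circ(k,1)$ such that:*

1. *the image of $\pi$ has finite index, and its kernel is finitely generated and non-elementary;*
2. *for $i=1,2$, the elements $\pi_i(a_1)$ and $\pi_i(a_2)$ do not commute;*
3. *$a_2=ha_1h$, and the planes spanned by the axes $\ell_1,\ell_2$ of $a_1,a_2$ meet only in $0$;*
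4. *$a_1$ and $h$ have algebraic entries.*

Let $\Delta$ be the $(4,4,4)$ triangle reflection group, and let $Q=\Delta^9$. The set $\mathcal X$ of standard generators of $Q$ consists of $27$ involutions. The remaining defining relations are $(xy)^4=1$ for $x,y$ in the same factor and $(xy)^2=1$ for $x,y$ in different factors.

**Lemma 3.2.** *For some $q\ge3$, a uniform lattice $L<\operatorname{Aut}(I_{8,q})$ maps onto $Q$ with finitely generated kernel.*

*Proof.* We use *white* symbols $u$ and $x$, and *black* symbols $v$ and $\bar x$, where $x\in\mathcal X$. For every $x\in\mathcal X$ take four cyclic words:
$$x\,\bar x\,u\,v\,u\,v\,u\,v\ \text{ (two copies)},\qquad x\,v\,x\,v\,u\,v\,u\,v,\qquad \bar x\,u\,\bar x\,u\,v\,u\,v\,u .$$
For every pair $x,y$ in different factors, take also $x\,\bar y\,x\,\bar y\,u\,v\,u\,v$. We call all these words *templates*. The colours alternate in each of them.

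Give every position of every template a different power of $2$ as a subscript. Let $\nu$ be a prime larger than twice the largest subscript. The generators of $L$ are involutions $x_i,\bar x_i,u_i,v_i$ with $i\in\mathbb Z/\nu$. There are $q=28\nu$ generators of each colour. For each template and each $j\in\mathbb Z/\nu$, we impose the relator obtained by adding $j$ to all its subscripts.

For two adjacent positions, the white subscript minus the black subscript determines the positions, even modulo $\nu$. Hence each white–black pair of generators occurs as a pair of adjacent letters at most once in these relators. For each white–black pair $\{g,g'\}$ that does not occur, we add the relator $(gg')^4$.

All relators have length $8$, and pieces have length at most one. So the presentation satisfies $C'(1/6)$ over a free product of groups of order two. By [LS, Ch. V.9], no non-empty reduced word of length less than $8$ is trivial in $L$.

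Form the Cayley graph with one edge for each involution, and fill each relator cycle with one octagon. The resulting complex is simply connected. At each vertex, every white–black pair spans exactly one corner, and there are no other corners. The complex is therefore $I_{8,q}$, and $L$ acts simply transitively on its vertices.

Let $K_L=\langle u_i,v_i: i\in\mathbb Z/\nu\rangle$. The two copies of the first template give $K_Lx_i=K_L\bar x_j$ for two different values of $i-j$. As $\nu$ is prime, all the $x_i$ and $\bar x_j$ lie in $K_Lx_0$. Taking inverses, they also lie in $x_0K_L$. The next two templates now give $x_0v_jx_0\in K_L$ and $x_0u_jx_0\in K_L$ for every $j$. Thus $K_L$ is normal.

The involutions $x_0K_L$ generate $L/K_L$. They satisfy the relations of $Q$, by the last template and the added relators. Conversely, the assignment $x_i,\bar x_i\mapsto x$ and $u_i,v_i\mapsto1$ respects every relator. Hence $L/K_L\simeq Q$. ∎

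**A reflection group.** Let $e_j\in\mathbb R^{2,1}$, $j\in\mathbb Z/8$, be the outward unit normals of a regular right-angled octagon, chosen with algebraic coordinates. Then $\langle e_j,e_{j+1}\rangle=0$. For non-adjacent sides, $\langle e_j,e_{j'}\rangle\le-1-\sqrt2$.

Add to $\mathbb R^{2,1}$ a Euclidean space with orthonormal basis $f_{j,i}$, where $j\in\mathbb Z/8$ and $1\le i\le q-1$. Set $f_{j,0}=e_j$, and consider the roots
$$f_{j,i}-f_{j,i+1}\qquad(0\le i\le q-2).$$
They are linearly independent and have squared length $2$. The product of two distinct roots is $0$, $-1$, or less than $-2$. Their span contains a negative vector. We identify this span with $\mathbb R^{k,1}$, where $k+1=8(q-1)$, using an algebraic basis.

By Vinberg's theorem [Vi], the reflections in these roots generate a discrete Coxeter group $W$, with exponents $2$, $3$, $\infty$ in the three respective cases. Its diagram is connected, so $W$ acts irreducibly. It is therefore Zariski dense in $\mathrm O(k,1)$ ([BdH], [ADLM, Thm. 1.1]).

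Let $A_j<W$ be the symmetric group permuting $f_{j,0},\dots,f_{j,q-1}$, and let $B_j<A_j$ be the stabilizer of $f_{j,0}$. The Coxeter presentation says that $W$ is generated by the $A_j$, subject to
$$[A_j,A_{j+1}]=1\qquad\text{and}\qquad [A_j,B_{j'}]=1\quad(j'\ne j).$$
Thus $W$ is the direct limit of an octagon of finite groups. Its face group is $B=\prod_jB_j$, its edge groups are $A_jB$, and its vertex groups are $A_jA_{j+1}B$. All its links are $K_{q,q}$, so it is non-positively curved. Its development is $I_{8,q}$ [BH, Ch. II.12], on which $W$ acts properly and cocompactly.

*Proof of Proposition 3.1.* Let $\Sigma<\Delta$ be an orientable surface subgroup of finite index. By Selberg's lemma, Theorem 2.2(1) and Lemma 3.2, there are:

- a torsion-free normal subgroup $W_0$ of finite index in $W$, contained in $\mathrm{SO}^\circ(k,1)$;
- a homomorphism $(\pi_1,\dots,\pi_9):W_0\to\Sigma^9$ with finitely generated kernel and image of finite index.

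Every non-trivial normal subgroup of $W_0$ is infinite, and hence Zariski dense in $\mathrm{SO}(k,1)$.

For $1\le i\le9$, consider the subgroup
$$W^{(i)}=\{w\in W:\ \pi_i(wgw^{-1})=\pi_i(g)\text{ for all }g\in W_0\}.$$
It is proper, since $\pi_i(W_0)$ is not abelian. So it fails to contain some $A_j$. There are nine indices $i$ and eight indices $j$. After renumbering, we may therefore assume that one $A_j$ lies in neither $W^{(1)}$ nor $W^{(2)}$.

The transpositions of $A_j$ lying in $W^{(i)}$ define an equivalence relation on $q$ points with at least two classes. For two such relations, some pair of points is inequivalent in both. We obtain a reflection $r\notin W^{(1)}\cup W^{(2)}$. Let $\alpha$ be its root.

Put $\pi=(\pi_1,\pi_2)$ and $K=\ker\pi$. The group $K$ is an extension of a finitely generated group by a finite index subgroup of $\Sigma^7$. It is thus finitely generated and Zariski dense, which proves (1).

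No group is a union of two proper subgroups. So there is $g\in W_0$ with $\pi_i(rgr)\ne\pi_i(g)$ for $i=1,2$. This property persists when $g$ is multiplied by an element of $K\cap rKr$. That subgroup is normal in $W_0$ and contains $[K,rKr]\neq1$, so it is Zariski dense. We may therefore also arrange that $\langle\alpha,g\alpha\rangle\ne\pm2$.

Set $a_1=r\cdot grg^{-1}\in W_0$. Then $\pi_i(a_1)\ne1$ for $i=1,2$. In particular $a_1$ has infinite order, so the mirrors of $r$ and $grg^{-1}$ do not cross. They are not asymptotic, by the choice of $g$. Hence $a_1$ is a pure translation.

Maximal cyclic subgroups of $\Sigma$ are malnormal. So the elements $g'\in W_0$ for which $\pi_i(g'a_1g'^{-1})$ commutes with $\pi_i(a_1)$ form a proper subgroup. Choose $g'$ outside these two subgroups, and put $a_2=g'a_1g'^{-1}$. This gives (2). Multiplying $g'$ by an element of the Zariski dense group $K$, we arrange that the planes of the two axes meet only in $0$.

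These planes span a copy of $\mathbb R^{3,1}$. There is a unique element $h$ of $\mathrm{SO}^\circ(3,1)\simeq\mathrm{PSL}_2(\mathbb C)$ which exchanges the attracting points of $a_1,a_2$ and also exchanges their repelling points. It is an involution and has algebraic entries. Extend it by the identity on the orthogonal complement. Then $ha_1h$ and $a_2$ are pure translations with the same oriented axis and the same length, so they are equal. ∎

## 4. Encoding a recursive sequence

**Proposition 4.1.** *Let $(s_j)_{j\ge0}$ be a recursive sequence in a finite set $S$, and let $T>0$. There exist*

- *a finite index subgroup $H<W_0$ containing powers $b_1=a_1^\mu$ and $b_2=a_2^\mu$ of translation length at least $T$,*
- *a transitive right $H$-set $Z$ whose stabilizers are finitely generated and non-elementary,*
- *points $p_s,p'_s\in Z$ for $s\in S$,*

*with the following properties.*

1. *If $u\in H$, $i,i'\in\{1,2\}$ and $d(\ell_i,u\ell_{i'})\le T$, then $u\in\langle b_i\rangle\langle b_{i'}\rangle$.*
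2. *The points $p_sb_1^l$ and $p'_sb_2^l$, for $s\in S$ and $l\in\mathbb Z$, are pairwise distinct, except for the equalities*
$$p_{s_j}b_1^{\,j}=p'_{s_{j+1}}b_2^{\,j+1}\qquad(j\ge0).$$

*Proof.* We first arrange (1). Choose small disjoint neighbourhoods of the four endpoints of $\ell_1,\ell_2$. We take them so small that a geodesic with both ends in one neighbourhood of an endpoint of one axis is at distance greater than $T$ from the other axis. For large $\mu$, the elements $b_1,b_2$ play ping-pong on these neighbourhoods and have translation length at least $T$. Let $F=\langle b_1,b_2\rangle$.

Suppose that $u\in F-\langle b_i\rangle\langle b_{i'}\rangle$. Up to this double coset, $u$ is a non-empty reduced word which does not begin with $b_i^{\pm1}$ and does not end with $b_{i'}^{\pm1}$. It sends both ends of $\ell_{i'}$ into one neighbourhood of an endpoint of $\ell_{3-i}$. Hence $d(\ell_i,u\ell_{i'})>T$, and (1) holds for $u\in F$.

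The non-commuting elements $\pi_1(b_1),\pi_1(b_2)$ freely generate a free subgroup of $\Sigma$. So $\pi_1$ is injective on $F$. By Theorem 2.2(4), $F$ is a retract of a finite index subgroup of $W_0$. Since $W_0$ is residually finite, $F$ is an intersection of finite index subgroups of $W_0$.

By discreteness, the set $\{u\in W_0:d(\ell_i,u\ell_{i'})\le T\}$ is a finite union of double cosets $\langle b_i\rangle u\langle b_{i'}\rangle$. Choose a finite index subgroup $H_0\supset F$ which omits those of the finitely many representatives that are not in $F$. Then (1) holds for all $u\in H_0$.

Next consider the recursively presented group
$$E_0=\big\langle\, x,\ y,\ p_s,\ p'_s\ (s\in S)\ \big|\ x^{-j}p_{s_j}x^{j}=y^{-(j+1)}p'_{s_{j+1}}y^{j+1},\ j\ge0\,\big\rangle .$$
In the free group on $x$ and the $p_s$, the elements $x^{-l}p_sx^l$ form a basis of a free subgroup. The same holds for the elements $y^{-l}p'_sy^l$ in the free group on $y$ and the $p'_s$. Thus $E_0$ is an amalgam of these two free groups, along subgroups generated by subsets of these bases. It follows that the only equalities among the elements $x^{-l}p_sx^l$ and $y^{-l}p_s'y^l$ are the defining relations. By Theorem 2.2(2), $E_0$ embeds in a finitely presented group $E$ with two generators.

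Choose a finite index subgroup $\Sigma_0<\Sigma$ with $\Sigma_0\times\Sigma_0\subset\pi(H_0)$. Regard $\Sigma$ as a Fuchsian group. The limit set of $\pi_i(F)$ is a proper subset of the circle. By Klein's combination theorem there are $w_i,w_i'\in\Sigma_0$ such that
$$\pi_i(b_1),\quad\pi_i(b_2),\quad w_i,\quad w_i'$$
freely generate a free group. By Theorem 2.2(4), this group is a retract of a finite index subgroup $\Sigma_i<\Sigma$. We obtain a surjection $\varphi_i:\Sigma_i\to E$ sending these four elements to $x$, $y$ and the two generators of $E$.

Let $H=H_0\cap\pi^{-1}(\Sigma_1\times\Sigma_2)$. It contains $b_1$ and $b_2$, and acts on $Z=E$ by
$$z\cdot u=\varphi_1(\pi_1(u))^{-1}\,z\,\varphi_2(\pi_2(u)).$$
The action is transitive because $\pi(H)$ contains $(w_1,1)$ and $(w_1',1)$. The elements $b_1$ and $b_2$ act by conjugation by $x$ and $y$, which gives (2).

The stabilizer of $1\in Z$ is the preimage in $H$ of the fibre product of $\varphi_1$ and $\varphi_2$. The fibre product is finitely generated by Theorem 2.2(3). By Proposition 3.1(1), the stabilizer is therefore finitely generated and non-elementary. ∎

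## 5. A chain with an accumulation set of positive measure

From now on, $n\ge n_0:=2k+1$. Put $Y=\mathbb H^k_{\mathbb R}\subset X$ and fix $o\in\ell_1$. Let $V$, $P_1$, $P_2$ be the $\mathbb K$-spans of $Y$, $\ell_1$, $\ell_2$ in $\mathbb K^{n,1}$. We have $P_1\cap P_2=0$ and $hP_1=P_2$.

Let $M<G$ be the copy of $\mathrm{SO}(n-1)$, $\mathrm{SU}(n-1)$ or $\mathrm{Sp}(n-1)$ that fixes $P_1$ pointwise. It commutes with all pure translations along $\ell_1$. For $m\in M$, the planes $Y$ and $hmY$ both contain $\ell_2$.

**Proposition 5.1.** *There exist a finite set $S$, elements $t_s\in hM$ for $s\in S$, a recursive sequence $(s_j)_{j\ge0}$ in $S$, and a constant $C$ with the following properties. For any $g_0\in G$, put*
$$g_{j+1}=g_jt_{s_j},\qquad Y_j=g_jY,\qquad o_j=g_jo .$$

1. *For every $s\in S$, $\partial Y\cap t_s\partial Y=\partial\ell_2$.*
2. *If $|j-j'|\ge2$, then $(y|y')_{o_j}\le C$ for all $y\in Y_j$ and $y'\in Y_{j'}$.*
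3. *There is a set of positive measure in $\partial X$, each point of which is the limit of a subsequence of the sets $\partial Y_j$.*

These properties do not depend on $g_0$. The proof uses a general position lemma and the construction of an arc.

For a word $\mathbf m=(m_1,\dots,m_l)\in M^l$, set
$$t(\mathbf m)=hm_1\cdots hm_l,\qquad V_j=hm_1\cdots hm_jV,\qquad \Pi_j=hm_1\cdots hm_jP_1 .$$
Here $V_0=V$. Note that $\Pi_j\subset V_{j-1}\cap V_j$ and $\Pi_j\cap\Pi_{j+1}=0$.

**Lemma 5.2.**

1. *Every element of $G$ equals $t(\mathbf m)$ for some non-empty word $\mathbf m$.*
2. *On an open dense subset of $M^l$, we have $V_{j-1}\cap V_j=\Pi_j$ for all $j\geq 1$, and $V_i\cap V_j=0$ whenever $j\ge i+2$.*
3. *Let $U\not\subset V$ be a line. On an open dense subset of $M^l$, we have $U\not\subset V_j$ for all $j$.*

*Proof.* Since $h^2=1$, the products $t(\mathbf m)$ form the group generated by $h$ and $M$. Put $U_1=P_1+P_2$ and $U_0=U_1^\perp$. The Lie algebra of $M$ contains the elements of $\operatorname{Lie}G$ that exchange $U_0$ with $U_1\cap P_1^\perp$ and vanish on $P_1$. The same holds for $hMh$ and $P_2$.

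As $P_1\cap P_2=0$, the subspaces $U_1\cap P_1^\perp$ and $U_1\cap P_2^\perp$ span $U_1$. So the sum of the two Lie algebras contains all elements exchanging $U_0$ and $U_1$. These elements form the $(-1)$-eigenspace of a non-trivial involution of the simple algebra $\operatorname{Lie}G$, and hence generate it. This proves (1).

The conditions in (2) and (3) are Zariski open in the connected group $M^l$. It suffices to satisfy them for one word, and we choose its letters successively.

As $m_j$ varies, $V_j$ runs through all subspaces of dimension $k+1$ containing $\Pi_j$. Let $U'$ be a subspace of dimension at most $k+1$. Since $(k+1)+(k-1)\le n-1$, a generic choice of $m_j$ gives
$$U'\cap V_j=U'\cap\Pi_j .$$
We apply this to $V_0,\dots,V_{j-1}$ and to $U$. By induction,
$$V_{j-2}\cap\Pi_j\subset\Pi_{j-1}\cap\Pi_j=0,$$
while $U$ and the $V_i$ with $i<j-2$ meet $V_{j-1}\supset\Pi_j$ only in $0$. This proves (2) and (3). ∎

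**An arc in the boundary.** Fix a point $\infty\in\partial X$ with algebraic coordinates, represented by a line not contained in $V$. Using algebraic coordinates, identify $\partial X-\{\infty\}$ with the unipotent radical $N=\mathbb K^{n-1}\times\operatorname{Im}\mathbb K$ of its stabilizer. The group law of $N$ has rational coefficients, and its Haar measure is equivalent to $\operatorname{Leb}$.

Let $\varrho$ be the left-invariant Cygan metric on $N$, with gauge $(|v|^4+|\tau|^2)^{1/4}$. Write $B(z,r)$ for its open balls, and $D_r\in G$ for the dilation by the factor $r$. The projection $N\to\mathbb K^{n-1}$ is $1$-Lipschitz, and is isometric on each horizontal line $\{z\cdot(tv,0):t\in\mathbb R\}$.

**Lemma 5.3.** *For each integer $R\ge1$, there exist an integer $J\geq1$ and a recursive sequence of rational points $z_i\in N$ and positive rational numbers $r_i\to0$ such that:*

1. *$\varrho(z_i,z_{i+1})\le r_i$ and $r_i/2\le r_{i+1}\le r_i$;*
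2. *$\varrho(z_i,z_{i'})\ge R(r_i+r_{i'})$ whenever $|i-i'|>J$;*
3. *the accumulation set of $(z_i)$ has positive measure.*

*Proof.* In this proof, a *segment* is a horizontal segment with rational endpoints, in the direction of a real coordinate axis of $\mathbb K^{n-1}$. A *path* is a concatenation of segments.

Nearby rational points are joined by a path of small diameter. Indeed, we first adjust the horizontal coordinates, and then adjust the central ones by lifting small rectangles. Hence two rational points of a connected open set are joined by a path in that set. Erasing loops makes the path embedded. Also, since $\dim N\ge3$, removing finitely many segments does not disconnect a connected open set.

List the open rational coordinate boxes as $\mathcal B_1,\mathcal B_2,\dots$, each occurring infinitely often. We construct increasing embedded paths $\beta_{\kappa-1}$ and decreasing connected finite unions of rational boxes $U_\kappa$. The set $U_\kappa$ will contain the endpoint of $\beta_{\kappa-1}$, and its closure will miss every segment of $\beta_{\kappa-1}$ except the last. Start with a box $U_1$ of measure $1$ and a segment $\beta_0\subset U_1$.

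Given $\beta_{\kappa-1}$ and $U_\kappa$, go straight on for a short distance. Then continue inside $U_\kappa-\beta_{\kappa-1}$ to a rational point, chosen in $\mathcal B_\kappa$ if this box meets $U_\kappa$. After erasing loops in the new part, we obtain $\beta_\kappa$.

Remove from $U_\kappa$ all segments of $\beta_\kappa$ except the last. What remains is open and connected, and has the same measure as $U_\kappa$. Choose $U_{\kappa+1}$ with closure in this set, containing the endpoint of $\beta_\kappa$, and losing measure at most $4^{-\kappa}$. All the requirements are decidable, so each choice can be made by exhaustive search.

The union of the $\beta_\kappa$ is an embedded arc $\beta$, with segments $\sigma_1,\sigma_2,\dots$. It accumulates at every point of $\bigcap_\kappa U_\kappa$, a set of measure at least $2/3$. In particular it has infinite length. Parametrize it by horizontal arclength, and let $T_l\to\infty$ be the starting time of $\sigma_l$.

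If $\sigma_l$ is a segment of $\beta_\kappa$ other than the last, it misses the closure of $U_{\kappa+1}$. That closure contains all segments added later. We can therefore compute decreasing positive rationals $\varepsilon_l\to0$ such that
$$\varrho(\sigma_l,\sigma_{l'})\ge2R\varepsilon_l\qquad\text{whenever }|l-l'|\ge2. \tag{5.1}$$

Put $J=6R$ and $\eta=1/(2J)$, and define
$$r(t)=\min_l\big(\varepsilon_l+\eta\max\{0,T_l-t\}\big).$$
This function is positive, non-increasing and $\eta$-Lipschitz. It is computable at rational times, and $r(t)\le\varepsilon_l$ for $t\ge T_l$. Define
$$\tau_0=0,\qquad r_i=r(\tau_i),\qquad \tau_{i+1}=\tau_i+r_i,\qquad z_i=\beta(\tau_i).$$
Then $\tau_i\to\infty$, $r_i\to0$ and $r_{i+1}\ge(1-\eta)r_i$. This gives (1) and (3).

For points on distinct non-adjacent segments, (2) follows from (5.1). Suppose instead that $z_i$ and $z_{i'}$ lie on the same segment or on adjacent ones, with $i'>i+J$. Adjacent segments either continue straight on or turn by a right angle. Projecting to $\mathbb K^{n-1}$, we get
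$$\varrho(z_i,z_{i'})\ge\frac{\tau_{i'}-\tau_i}{\sqrt2}\ge\frac{J(1-\eta)^Jr_i}{\sqrt2}\ge\frac{3Rr_i}{\sqrt2}\ge R(r_i+r_{i'}). \qquad ∎$$

*Proof of Proposition 5.1.* Choose a compact neighbourhood $\mathcal O$ of $1$ in $G$, semialgebraic over $\mathbb Q$, such that $e^{-1}\infty\not\subset V$ for all $e\in\mathcal O$. Let
$$\mathcal K=\{zD_r:\ z\in N,\ \varrho(1,z)\le1,\ \tfrac12\le r\le1\}.$$
We call a non-empty word $\mathbf m$ *$R$-good* for $(e,f)\in\mathcal O\times\mathcal K$ if
$$f^{-1}e\,t(\mathbf m)\in\operatorname{int}\mathcal O\qquad\text{and}\qquad e\,t(\mathbf m')\,\partial Y\subset B(1,R)$$
for every initial subword $\mathbf m'$ of $\mathbf m$, including the empty one. This is an open condition on $(e,f,\mathbf m)$.

By Lemma 5.2(1), some word satisfies $t(\mathbf m)=e^{-1}f$. By Lemma 5.2(3), a small perturbation of it is $R$-good for some $R$. Compactness now gives an integer $R$ and finitely many non-empty open sets of words $\mathcal V_1,\dots,\mathcal V_A$ with this property: for each $(e,f)$, all words in one of the $\mathcal V_a$ are $R$-good.

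Apply Lemma 5.3 with $R+1$, to obtain $J$, $z_i$ and $r_i$. For each $a$ and each $c\in\mathbb Z/(J+1)$, choose a word $\mathbf m_{a,c}\in\mathcal V_a$ with algebraic entries. We require that every concatenation of these words with pairwise distinct indices $c$ satisfy Lemma 5.2(2). This is possible, because it imposes finitely many open dense conditions and algebraic points are dense in $M$.

Let $S$ be the set of positions in the words $\mathbf m_{a,c}$. Put $t_s=hm_s$, where $m_s$ is the letter in position $s$. Then $V\cap t_sV=P_2$. The only points of $\partial Y$ in $P_2$ are the ends of $\ell_2$, so (1) holds.

Put $f_i=z_iD_{r_i}$, so that $f_i^{-1}f_{i+1}\in\mathcal K$. Take $g_0=f_0$ and $e_0=1$. Given $e_i\in\mathcal O$, let $a$ be the least index for which $\mathbf m_{a,\,i\bmod(J+1)}$ is $R$-good for $(e_i,f_i^{-1}f_{i+1})$. Call this word $\mathbf m^{(i)}$, and define $e_{i+1}\in\mathcal O$ by
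$$f_ie_i\,t(\mathbf m^{(i)})=f_{i+1}e_{i+1}.$$
All the matrices involved are algebraic, so Tarski's theorem makes this procedure effective. The concatenation $\mathbf m^{(0)}\mathbf m^{(1)}\cdots$ therefore defines a recursive sequence $(s_j)$.

The indices $j$ fall into consecutive blocks. For $j$ in block $i$, we have $g_j=f_ie_it(\mathbf m')$ with $\mathbf m'$ a proper initial subword of $\mathbf m^{(i)}$. Consequently $f_i^{-1}g_j$ lies in a fixed compact set, and
$$\partial Y_j\subset B(z_i,Rr_i). \tag{5.2}$$
Together with Lemma 5.3(3), this proves (3).

Finally, let $j,j'$ belong to blocks $i,i'$, with $|j-j'|\ge2$.

- If $|i-i'|\le J$, there are only finitely many possibilities for $g_j^{-1}g_{j'}$. Each satisfies $V\cap g_j^{-1}g_{j'}V=0$, by the choice of the words.
- If $|i-i'|>J$, then (5.2) and Lemma 5.3(2) show that $f_i^{-1}\partial Y_j\subset B(1,R)$, while $f_i^{-1}\partial Y_{j'}$ misses $B(1,R+1)$.

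In both cases, the Gromov products at $o_j$ between $\partial Y_j$ and $\partial Y_{j'}$ are uniformly bounded. Now (F1) gives (2). ∎

## 6. The group and its limit set

We keep the data of Proposition 5.1. Adding a duplicate letter to $S$, we may assume that $s_j\ne s_0$ for $j\ge1$. We choose $g_0=t_{s_0}^{-1}$, so that $g_1=1$, $Y_1=Y$ and $\ell_1\subset Y_0\cap Y_1$.

**Lemma 6.1.** *There is a constant $C_1$ with the following property. Suppose that $\{Y',Y''\}=\{Y,t_sY\}$ for some $s\in S$, and let $x\in Y'$, $y\in Y''$. If $\bar x$ is the projection of $x$ to $\ell_2$, then $(x|y)_{\bar x}\le C_1$.*

*Proof.* Pure translations along $\ell_2$ preserve both planes, so we may fix $\bar x$. If the products were unbounded, some sequences of points $x$ and $y$ would converge to a common point of $\partial Y'\cap\partial Y''=\partial\ell_2$. But points projecting to $\bar x$ do not accumulate on $\partial\ell_2$. ∎

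Set
$$C_2=\max\{C+d(o,ho),\ C_1+c_0\},$$
and fix $T>3C_2+3\delta_0$. Apply Proposition 4.1 to this $T$ and the sequence $(s_j)$.

**Definition of $\Gamma$.** We call the orbits $p_s\langle b_1\rangle$ and $p'_s\langle b_2\rangle$ in $Z$ the *tracks* of types $1$ and $2$. Tracks of the same type are disjoint. Tracks of different types meet exactly at the *crossings*
$$\zeta_j=p_{s_{j-1}}b_1^{\,j-1}=p'_{s_j}b_2^{\,j}\qquad(j\ge1).$$
We allow two kinds of moves on $G\times Z$:

- *slides* $(f,z)\leftrightarrow(fu,zu)$, for $u\in H$;
- *jumps* $(f,p'_sb_2^l)\leftrightarrow(ft_s,p_sb_1^l)$, for $l\in\mathbb Z$ and $s\ne s_0$.

The moves commute with left multiplication on $G$. Hence
$$\Gamma=\{\gamma\in G:\ (1,\zeta_1)\text{ is joined to }(\gamma,\zeta_1)\text{ by moves}\}$$
is a subgroup of $G$.

Since $M$ commutes with $b_1$, we have
$$b_2t_s=t_sb_1. \tag{6.1}$$
So every jump is a composition of slides and a jump with $l=0$. Choose $c_s,c_s'\in H$ with $\zeta_1c_s=p_s$ and $\zeta_1c'_s=p'_s$. Then $\Gamma$ is generated by $\operatorname{Stab}_H(\zeta_1)$ and the elements $c'_st_sc_s^{-1}$, $s\ne s_0$. In particular, $\Gamma$ is finitely generated.

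**Proposition 6.2.** *The set $\Gamma\,\partial Y$ is not dense in $\partial X$.*

*Proof.* Choose a ray in $Y_0$ issuing from $o$ orthogonally to $\ell_1$, and let $\xi_0$ be its endpoint. Let $x_0$ be any point of this ray with $d(o,x_0)>T$.

Fix $\gamma\in\Gamma$, and join $(1,\zeta_1)$ to $(\gamma,\zeta_1)$ using as few jumps as possible. We call $fY$ the *sheet* of $(f,z)$. Slides do not change the sheet. Let $Y^1=Y,\dots,Y^p=\gamma Y$ be the successive sheets visited.

We put $Y^0=Y_0$, and regard the path as entering $Y^1$ along the track $p_{s_0}\langle b_1\rangle$. For $1\le i\le p$, the sheets $Y^{i-1}$ and $Y^i$ share a geodesic $\lambda_i$, with $\lambda_1=\ell_1$. This configuration is a translate of $Y$, $t_sY$ and $\ell_2$ for some $s$.

Let $w\in Y^p$ be any point with $d(w,\lambda_p)>T$. Put $\lambda_0=\{x_0\}$ and $\lambda_{p+1}=\{w\}$. We claim that
$$(x_0|w)_o\le C_2+\delta_0. \tag{6.2}$$

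*Short sheets.* Call $Y^i$ *long* if $d(\lambda_i,\lambda_{i+1})>T$, and *short* otherwise. The sheets $Y^0$ and $Y^p$ are long.

Suppose that $Y^i$ is short. The path enters it at some $(f,z)$ on a track of type $\epsilon$. It leaves from $(fu,zu)$ on a track of type $\epsilon'$, where $u\in H$. Thus $\lambda_i=f\ell_\epsilon$ and $\lambda_{i+1}=fu\ell_{\epsilon'}$. By Proposition 4.1(1),
$$u=b_\epsilon^{\,l}\,b_{\epsilon'}^{\,l'}\qquad\text{for some }l,l'\in\mathbb Z .$$

If $\epsilon=\epsilon'$, the two tracks coincide. For $i=1$ this is impossible, since no jump uses the letter $s_0$. For $i>1$, (6.1) replaces the two jumps by a slide, contrary to minimality. Hence $\epsilon\ne\epsilon'$, and $zb_\epsilon^l$ is a crossing $\zeta_j$.

Call $\phi=fb_\epsilon^l$ the *frame* of the short sheet. By (6.1), its two neighbours are $\phi t_{s_{j-1}}^{-1}Y$ and $\phi t_{s_j}Y$. So these three sheets are the images of $Y_{j-1},Y_j,Y_{j+1}$ under $\phi g_j^{-1}$. We *mark* the point $\phi o$ on $\phi\ell_1$, and the point $\phi ho=\phi t_{s_j}o$ on $\phi\ell_2$. If $i=1$, then $\phi=1$, because $\zeta_1$ is the only crossing on the track $p_{s_0}\langle b_1\rangle$.

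*Runs.* Consider two consecutive short sheets. One of them meets their common geodesic through a track of type $2$; let its frame be $\phi$ and its crossing be $\zeta_j$. By (6.1), the other has frame $\phi'=\phi t_{s_j}b_1^l$ and crossing $\zeta_{j+1}b_1^l$, for some $l$. There are two possibilities.

- If $l\neq0$, the two marks on the common geodesic are at distance at least $T$.
- If $l=0$, the marks coincide, and $\phi'g_{j+1}^{-1}=\phi g_j^{-1}$.

A *run* is a maximal string $Y^{a+1},\dots,Y^{b-1}$ of consecutive short sheets whose adjacent marks coincide. By the preceding discussion, a single element of $G$ carries $Y^a,\dots,Y^b$ to consecutive planes $Y_j,\dots,Y_{j'}$ of the chain, in increasing or decreasing order, with $|j-j'|\ge2$. It carries the marks of the run on $\lambda_{a+1}$ and $\lambda_b$ to points within $d(o,ho)$ of $o_j$ and $o_{j'}$ respectively.

*Long segments.* If $\lambda_i$ lies between two long sheets, mark on it the point nearest to $\lambda_{i-1}$. Also mark $x_0$ and $w$. Now list, in order, the following segments:

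- in each long sheet $Y^i$, the segment from the mark on $\lambda_i$ to the mark on $\lambda_{i+1}$;
- on each $\lambda_i$ with two distinct marks, the segment from the mark of $Y^{i-1}$ to the mark of $Y^i$.

All of them have length at least $T$. The first is $[x_0,o]$, and the last ends at $w$. We verify (2.2), with the constant $C_2$, for two consecutive segments $[x,y]$ and $[x',y']$.

Suppose first that they lie in adjacent long sheets $Y^{i-1}$ and $Y^i$. Then $y=x'$, so $(y|y')_{x'}=0$. By (F2), the projection of $x\in\lambda_{i-1}$ to $\lambda_i$ is within $c_0$ of $y$. Lemma 6.1 gives $(x|y')_y\le C_1+c_0$.

Otherwise they are separated by exactly one run $Y^{a+1},\dots,Y^{b-1}$. Then $[x,y]\subset Y^a$ and $[x',y']\subset Y^b$, and $y,x'$ are the marks of the run on $\lambda_{a+1},\lambda_b$. Proposition 5.1(2) bounds both $(x|y')_y$ and $(y|y')_{x'}$ by $C+d(o,ho)$.

Lemma 2.1 now proves (6.2). The permitted points $w$ accumulate at every point of $\gamma\,\partial Y$. Letting also $x_0\to\xi_0$, we obtain
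$$(\xi_0|\xi)_o\le C_2+\delta_0\qquad\text{for all }\xi\in\Gamma\,\partial Y .$$
Thus $\Gamma\,\partial Y$ misses a neighbourhood of $\xi_0$. ∎

**Proof of Theorem 1.1.** Let $\Lambda$ be the accumulation set of $\Gamma o$ in $\partial X$. For $j\ge1$, a jump takes $(g_j,\zeta_j)$ to $(g_{j+1},\zeta_{j+1})$. So $(1,\zeta_1)$ is joined to every $(g_j,\zeta_j)$, and hence
$$g_j\operatorname{Stab}_H(\zeta_j)\,g_j^{-1}\subset\Gamma .$$
This subgroup is discrete and non-elementary, and it preserves $Y_j$. Therefore $\Lambda$ meets $\partial Y_j$ for every $j\ge1$. Since $\Lambda$ is closed, Proposition 5.1(3) gives $\operatorname{Leb}(\Lambda)>0$.

A proper algebraic subgroup of $G$ either fixes a point of $\partial X$ or preserves a proper totally geodesic subspace of $X$ (see [ChG]). The group $\Gamma$ fixes no boundary point, since it contains a non-elementary discrete group. It preserves no proper totally geodesic subspace, since $\operatorname{Leb}(\Lambda)>0$. So $\Gamma$ is Zariski dense.

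The Lie algebra of the closure of $\Gamma$ is therefore an ideal of $\operatorname{Lie}G$, and $\Gamma$ is either discrete or dense. Proposition 6.2 excludes density.

Thus $\Gamma$ is discrete, and $\Lambda$ is the smallest non-empty closed $\Gamma$-invariant subset of $\partial X$. It is contained in the closure of $\Gamma\,\partial Y$, so $\Lambda\ne\partial X$. The topological boundary of $\Lambda$ is non-empty, closed and invariant, and hence equals $\Lambda$. So $\Lambda$ is nowhere dense.

By Selberg's lemma we may pass to a torsion-free subgroup of finite index. This preserves finite generation, Zariski density and the limit set. ∎

**Proof of Corollary 1.2.** Since $\Lambda\neq\partial X$, the group $\Gamma$ has infinite covolume. Corlette's bound $\delta\le4n$ holds for every torsion-free discrete subgroup of infinite covolume in $\mathrm{Sp}(n,1)$, $n\ge2$ ([Co]; see also [Le]).

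The measure $\operatorname{Leb}$ is conformal of dimension $4n+2$, and is comparable to the Hausdorff measure of that dimension. As $\Lambda$ is invariant and has positive measure, we get $\dim_H\Lambda=4n+2$, and $\operatorname{Leb}|_\Lambda$ is a non-zero atomless conformal measure.

Finally,
$$\sum_{\gamma\in\Gamma}e^{-(4n+2)\,d(o,\gamma o)}<\infty .$$
For each fixed radius, the terms of this series bound, up to a constant, the measures of the shadows of the balls about the points $\gamma o$. By the Borel–Cantelli lemma, the conical limit set is null. ∎
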